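\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dreg}{\mathcal{G}_{n,\Delta}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\conv}{conv}

\title[Metric dimension reduction for all distortions]{The metric dimension reduction modulus\\ in the full range of distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k_n^\alpha(\ell_\infty)$ be the least $k$ for which each $n$--point metric space embeds with distortion $\alpha$ into a $k$--dimensional normed space, chosen to suit the metric. Altschuler and Tikhomirov found its order for $\alpha=\Omega(\log n)$ and asked about smaller distortion. We prove that, up to universal constant factors,
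\[
k_n^\alpha(\ell_\infty)=\frac{n^{\Theta(1/\alpha)}\,\log n}{\log\big(2+\frac{\alpha}{\log n}\big)}\qquad\text{for all }1\le\alpha\le n .
\]
In particular, dimension $O(\log n)$ forces distortion $\Omega(\log n)$, whichever norm is used. The lower bound holds for random regular graphs of any fixed degree. For $\alpha=\Omega(\log n)$ we show that it holds for \emph{every} bounded--degree expander. This follows from a new covering estimate for Lipschitz images of expanders in arbitrary normed spaces.
\end{abstract}

\maketitle

\section{Introduction}

Bourgain's theorem \cite{Bou85} and the Johnson--Lindenstrauss lemma \cite{JL84} together place any $n$--point metric space in $O(\log n)$ dimensions with distortion $O(\log n)$. That embedding is Euclidean. If the norm may be designed for the metric at hand, one could hope to keep the dimension and lower the distortion. We show that this is impossible, and we determine the whole trade-off between the two parameters.

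\begin{definition}[Metric dimension reduction modulus \cite{Nao18}]
For a finite metric space $(M,\varrho)$ and $\alpha\ge1$, let $\dim_\alpha(M)$ be the least dimension of a normed space $X$ admitting a map $x:M\to X$ with
\begin{equation}\label{eq:embedding}
\alpha^{-1}\varrho(u,v)\le\|x_u-x_v\|_X\le\varrho(u,v)\qquad\text{for all }u,v\in M.
\end{equation}
The \emph{modulus} $k_n^\alpha(\ell_\infty)$ is the maximum of $\dim_\alpha(M)$ over all $n$--point spaces $M$.
\end{definition}

The study of this quantity goes back to \cite{JL84,Bou85,JLS87}, and its history is told in \cite[Section 1.3]{Nao18}. The best upper bound is due to Matou\v{s}ek \cite{Mat96} and to Abraham, Bartal and Neiman \cite{ABN11}. Two lower bounds are known. Matou\v{s}ek \cite{Mat96} proved the bound $n^{c/\alpha}$, and Naor \cite{Nao17,Nao21} showed that it holds for every bounded--degree expander. Altschuler and Tikhomirov \cite{AT25} matched the upper bound for $\alpha=\Omega(\log n)$, which answered a question from \cite{Nao18}. Since the modulus is nonincreasing in $\alpha$, these results combine as follows.

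\begin{theorem}[State of the art \cite{Mat96,ABN11,Nao18,AT25}]
There are universal constants $c,C>0$ such that for $n\ge2$ and $1\le\alpha\le n$,
\begin{equation}\label{eq:known}
c\,\max\bigg\{n^{c/\alpha},\ \frac{\log n}{\log\big(2+\frac{\alpha}{\log n}\big)}\bigg\}
\le k_n^\alpha(\ell_\infty)\le
C\,\frac{n^{C/\alpha}\,\log n}{\log\big(2+\frac{\alpha}{\log n}\big)} .
\end{equation}
\end{theorem}

The left side is the maximum of two terms, and the right side is their product. For $\alpha=O(\log n/\log\log n)$ the discrepancy can be absorbed into the exponent. Above that threshold it cannot. For instance, \eqref{eq:known} leaves open whether dimension $O(\log n)$ is compatible with distortion $O(\log n/\log\log n)$. The following question closes \cite{AT25}.

\begin{problem}[Altschuler--Tikhomirov \cite{AT25}]
How does $k_n^\alpha(\ell_\infty)$ behave when $\frac{\log n}{\log\log n}\le\alpha\le\log n$?
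\end{problem}

Our main result is that the product is the correct answer.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that for all $n\ge2$ and $1\le\alpha\le n$,
\[
c\,\frac{n^{c/\alpha}\,\log n}{\log\big(2+\frac{\alpha}{\log n}\big)}
\le k_n^\alpha(\ell_\infty)\le
C\,\frac{n^{C/\alpha}\,\log n}{\log\big(2+\frac{\alpha}{\log n}\big)} .
\]
\end{theorem}

Only the lower bound is new. As in Matou\v{s}ek's theorem, the constant in the exponent is not identified. That ambiguity disappears when one solves for the distortion: for $\log n\le d\le n$, the least distortion with which all $n$--point metric spaces embed into $d$--dimensional normed spaces is
\[
\Theta\bigg(\frac{\log n}{\log\big(1+\frac d{\log n}\big)}\bigg).
\]

\subsection{Graph embeddings}
Graphs carry the shortest--path metric $d_G$. The hard instances for Theorem~\ref{thm:main} are random regular graphs.

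\begin{theorem}[Random regular graphs]\label{thm:random}
Fix $\Delta\ge3$, and let $\bG$ be a uniformly random $\Delta$--regular graph on $[n]$, with $\Delta n$ even. There is $c=c(\Delta)>0$ such that with probability $1-o(1)$, simultaneously for all $\alpha\ge1$,
\[
\dim_\alpha(\bG)\ge c\,\frac{n^{c/\alpha}\,\log n}{\log\big(2+\frac{\alpha}{\log n}\big)} .
\]
\end{theorem}

For $\alpha=\Omega(\log n)$ this is the graph theorem of \cite{AT25}. Their superexponential tail bound in that range also comes out of our proof; see Remark~\ref{rem:tail}.

We further show that in the range treated in \cite{AT25} no randomness is needed. The \emph{spectral gap} of a $\Delta$--regular graph is $1-\lambda_2/\Delta$, where $\lambda_2$ is its second largest adjacency eigenvalue.

\begin{theorem}[All expanders]\label{thm:expanders}
For $\Delta\ge3$ and $\gamma>0$ there is $c=c(\Delta,\gamma)>0$ such that every $\Delta$--regular graph $G$ on $[n]$ with spectral gap at least $\gamma$ satisfies
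\[
\dim_\alpha(G)\ge c\,\Big(1+\frac{\log n}{\alpha}\Big)^{1/8}\frac{\log n}{\log\big(2+\frac{\alpha}{\log n}\big)}
\qquad\text{for all }\alpha\ge1 .
\]
\end{theorem}

By \eqref{eq:known}, this is sharp for $\alpha\le n$ with $\alpha=\Omega(\log n)$, so any explicit expander family is extremal there. At $\alpha=\Theta(\log n)$, the previous bound for general expanders was $\Omega(\log n/\log\log\log n)$, a consequence of Naor's inequality (see the discussion in \cite{AT25}). Theorem~\ref{thm:expanders} rests on the following estimate, in which neither $n$ nor the degree appears.

\begin{theorem}[Covering the image of an expander]\label{thm:entropy}
Let $G$ be a regular graph on $[n]$ with spectral gap $\gamma>0$, and let $x:G\to X$ be a $1$--Lipschitz map into a $d$--dimensional normed space. There is a set $V^*$ of at least $n/2$ vertices such that, for every $r\ge1$, the set $x(V^*)$ can be covered by $\exp(Cd\,r^{-1/8})$ balls of radius $r/\gamma$. Here $C$ is a universal constant.
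\end{theorem}

\subsection{Technical overview}
All the lower bounds come from finding a \emph{cluster}: a ball of small radius $K$ that contains the images of $\sqrt n$ vertices under a given $1$--Lipschitz map. In a bounded--degree graph, two of these vertices are at distance $\Omega(\log n)$, so the distortion is $\Omega(\log n/K)$.

\subsubsection{Existing methods}
Naor's inequality gives a cluster of radius $O(\log d)$. We need radius $O(\log(2+d/\log n))$. The argument of \cite{AT25} takes a union bound over a net of all $d$--dimensional norms. Such a net is doubly exponential in $d$, which confines that argument to $d\le c\log n$. When $d$ is a large multiple of $\log n$, a norm can store the entire graph, so a description of the norm is too expensive to include in a union bound.

\subsubsection{Averages of edges}
We describe only a small part of the norm. Let $t$ be of order $d/\log n$. By Pisier's theorem on regular ellipsoids, each edge vector is a sum $a+b$. Here $a$ lies in a subset $A$ of the unit ball with $|A|\le n^{1/10}$, and $b$ has Euclidean length $O(t)$. For a single edge the error $b$ is too large to be ignored.

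We therefore average $O(t^4)$ random edges leaving a common region of the graph, in the spirit of Maurey's empirical method \cite{Pis81}. The errors $b$ concentrate around their mean, and the average of the vectors $a$ remains in $\conv A$. So the average lies near a translate of a polytope with few vertices, and such a polytope is cheap to describe. If there is no cluster, the translates belonging to different regions overlap little. Each averaged group of edges is then a coincidence of probability $n^{-\Omega(1)}$.

\subsubsection{The union bound}
There are about $n/t^4$ disjoint groups of edges. To beat the cost of recording the embedding, we contract the graph onto $n/t^6$ seeds, moving each vertex by $O(\log t)$. Compression onto seeds is an idea from \cite{AT25,ADTT25}. We record the positions of the seeds by their increments along a spanning tree, so no multiscale net is needed.

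\subsubsection{Arbitrary expanders}
For Theorem~\ref{thm:entropy} we use a projection in convex order, as studied by Gozlan and Juillet \cite{GJ20}. The reference measure is a Gaussian restricted to a multiple of the dual ball. The projection splits $x$ into a Euclidean part, which the spectral gap controls, and a remainder $\psi$. The values of $\psi$ label a partition of that dual ball into convex sets with small barycenters. Caffarelli's theorem shows that these sets are large, and Sudakov's inequality then shows that most of the image of $\psi$ has small doubling dimension.

\subsection{Asymptotic notation}
Logarithms are natural, and $o(1)$ refers to $n\to\infty$. The letters $c,C$ denote positive constants that may change from line to line. They are universal unless a dependence is indicated. We write $\EE_v$ for the average over vertices and $\EE_{u\sim v}$ for the average over edges.

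\section{Preliminaries}

\subsection{Useful facts on regular graphs}
Write $\bG\sim\dreg$ for a uniformly random simple $\Delta$--regular graph on $[n]$.

\begin{lemma}[Friedman \cite{Fri08}]\label{lem:friedman}
For each $\Delta\ge3$ there is $\gamma_\Delta>0$ such that $\bG\sim\dreg$ has spectral gap at least $\gamma_\Delta$ with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:spread}
For $\Delta\ge 3$, large $n$, and any set $F$ of pairs from $[n]$, we have $\PP(F\subset E(\bG))\le (C_\Delta/n)^{|F|}$.
\end{lemma}

\begin{proof}
We use the configuration model, which is simple with probability at least $c_\Delta$ \cite{Wor99}. Put $j=|F|$ and $M=\Delta n/2$; we may assume $1\le j\le M$. There are at most $\Delta^{2j}$ ways to realize $F$ by disjoint pairs of half--edges. Each occurs with probability $\prod_{i<j}(2M-2i-1)^{-1}\le((2M-1)!!)^{-j/M}\le(e/M)^j$.
\end{proof}

If a regular graph $G$ has spectral gap at least $\gamma$, then every $F:[n]\to\RR^d$ satisfies the Poincar\'e inequality for the Euclidean norm $|\cdot|$:
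\begin{equation}\label{eq:poincare}
\EE_v|F_v-\EE F|^2\le\frac1{2\gamma}\,\EE_{u\sim v}|F_u-F_v|^2 .
\end{equation}
Applied to an indicator, this shows that a set $S$ with $|S|\le n/2$ has at least $\gamma|S|/2$ outside neighbors. Hence
\begin{equation}\label{eq:growth}
\text{each ball of radius $h$ in $G$ has at least }\min\{n/2,\,(1+\gamma/2)^h\}\text{ vertices.}
\end{equation}

The next lemma is a special case of Naor's theorem \cite{Nao21}. We include its short proof.

\begin{lemma}\label{lem:naor}
If $G$ is regular with spectral gap $\gamma>0$, and $x:G\to X$ is $1$--Lipschitz with $\dim X=d$, then some ball of radius $C\gamma^{-1}\log(2d)$ contains $x_v$ for at least $n/2$ vertices $v$.
\end{lemma}

\begin{proof}
Assume $\EE_v x_v=0$, and let $Q$ be the lazy random walk matrix of $G$. Then $\|x_v-(Q^jx)_v\|_X\le j$. By John's theorem, $X$ is $\sqrt d$--isomorphic to a Euclidean space. Thus $R=(\EE_v\|x_v\|_X^2)^{1/2}$ satisfies $R\le j+\sqrt d\,(1-\gamma/2)^jR$. Taking $j=\lceil2\gamma^{-1}\log(2\sqrt d)\rceil$ gives $R\le2j$, and Markov's inequality concludes the proof.
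\end{proof}

\subsection{Regular ellipsoids}
Let $N(K,K')$ be the least number of translates of $K'$ that cover $K$. We write $B_X$ for the unit ball of $X$, and $B_2$ for the Euclidean unit ball. The volumetric bound $N(RB_X,rB_X)\le(1+2R/r)^{\dim X}$ is used without comment.

\begin{lemma}[Pisier {\cite[Chapter 7]{Pis89}}]\label{lem:pisier}
There is a universal constant $C_0\ge1$ such that every $d$--dimensional normed space $X$ can be identified with $\RR^d$ so that, for all $t\ge1$,
\[
\max\big\{N(B_X,tB_2),\ N(B_2,tB_X),\ N(B_2,tB_{X^*})\big\}\le e^{C_0d/t}.
\]
Here $B_{X^*}$ is the polar of $B_X$ with respect to the standard inner product.
\end{lemma}

Pisier's theorem allows $t^p$ in place of $t$ for any $p<2$, and the optimal form was recently found in \cite{PP26}. The case $p=1$ is enough here. \emph{From now on, every normed space is identified with $\RR^d$ as in Lemma~\ref{lem:pisier}.} For $t=2C_0d$ the covering numbers are less than $2$, so by symmetry
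\begin{equation}\label{eq:radius}
B_X\subset 2C_0d\,B_2 .
\end{equation}

\subsection{Gaussian measure}
Let $\mu$ be the standard Gaussian measure on $\RR^d$, and let $Z\sim\mu$. We use three classical facts.
\begin{itemize}
\item \emph{Anderson's inequality.} If $K$ is convex and symmetric, then $\mu(K+y)\le\mu(K)$ for all $y$.
\item \emph{Sudakov's inequality.} If $p_1,\dots,p_N$ have mutual Euclidean distances at least $\delta$, then $\EE\max_i\langle Z,p_i\rangle\ge c\,\delta\sqrt{\log N}$.
\item \emph{Caffarelli's contraction theorem} (\cite{Caf00}; see \cite[Theorem 2.2]{GJ20}). If $R$ is closed and convex with $\mu(R)>0$, there is a $1$--Lipschitz map $T$, the gradient of a convex function, such that $T(Z)\sim\mu(\,\cdot\,|R)$.
\end{itemize}
Like any $1$--Lipschitz gradient of a convex function, this map satisfies
\begin{equation}\label{eq:cocoercive}
|T(y)-T(y')|^2\le\langle T(y)-T(y'),\,y-y'\rangle .
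\end{equation}

\section{Construction of the discretization scheme}\label{sec:templates}

This section is deterministic. We show that a graph with a Lipschitz map that has no cluster must contain a subgraph from a short list. The list makes no reference to the norm. The following notion is a variant of the sparse tuples of \cite{AT25}.

\begin{definition}[Sparse maps]
A map $x:[n]\to X$ is \emph{$K$--sparse} if every closed ball of radius $K$ in $X$ contains $x_v$ for fewer than $\sqrt n$ vertices $v$.
\end{definition}

\noindent{\bf Notation.}
Fix $\Delta\ge3$, and let $n$ be sufficiently large in terms of $\Delta$. The parameters are a real number $t$ and integers $h,d$ with
\begin{equation}\label{eq:parameters}
2\le t\le(\log n)^{1/5},\qquad h\ge1,\qquad 1\le d\le\frac{t\log n}{10\,C_0}.
\end{equation}
In particular $e^{C_0d/t}\le n^{1/10}$ and $d\le\log^2n$. Put
\[
L=\lceil16t^4\rceil\le 17t^4,\qquad g=\Big\lceil\frac n{8L}\Big\rceil,\qquad H=\Delta^{2h+1},\qquad \Lambda=\frac1{t\sqrt d}\,\mathbb Z^d .
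\]
For $y\in\RR^d$, let $\hat y$ be a nearest point of $\Lambda$, so that $|y-\hat y|\le 1/(2t)$. Since $\operatorname{vol}(B_2)\le(2\pi e/d)^{d/2}$, comparing volumes gives
\begin{equation}\label{eq:lattice}
|\Lambda\cap RB_2|\le(7Rt)^d\qquad\text{whenever }Rt\ge1 .
\end{equation}

\begin{definition}[Template]
A \emph{template} consists of the following data.
\begin{itemize}
\item[(T1)] A tree $T$ on $[n]$ with some edges marked. Deleting the marked edges leaves at most $n/(1000t^6)$ components, called \emph{cells}, each with at most $H$ vertices.
\item[(T2)] A nonempty set $\hat A\subset\Lambda\cap3C_0d\,B_2$ with $|\hat A|\le n^{1/10}$. We put $\cK=\conv\hat A+\frac3tB_2$.
\item[(T3)] Points $\hat z_W,\hat y_W\in\Lambda$ for each cell $W$, with $|\hat y_W-\hat z_W|\le3t$. The cell of vertex $1$ has $\hat z_W=0$. For any other cell $W$, with parent cell $W'$ in the tree rooted at $1$, we require $\hat z_W-\hat z_{W'}\in\hat A+3tB_2$.
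\end{itemize}
These data must also satisfy:
\begin{itemize}
\item[(T4)] Each point of $\RR^d$ lies in $\hat y_W+\cK$ for at most $n^{3/5}$ cells $W$.
\end{itemize}
For a vertex $w$ in the cell $W$, we write $\hat z_w=\hat z_W$.
\end{definition}

\begin{definition}[Star]
A \emph{star} of a template is a sequence of ordered pairs $(v_i,w_i)_{i=1}^L$ of vertices such that $v_1,\dots,v_L$ lie in one cell $W$ and
\begin{equation}\label{eq:star}
\frac1L\sum_{i=1}^L\hat z_{w_i}\in\hat y_W+\cK .
\end{equation}
A \emph{witness} is a template together with a set of $g$ of its stars, such that the $gL$ pairs $\{v_i,w_i\}$ in these stars are distinct edges of the complete graph and none belongs to $T$. These edges and the edges of $T$ are the $n-1+gL$ \emph{edges of the witness}.
\end{definition}

\begin{lemma}[Cardinality estimates]\label{lem:count}
There are at most $n^{n-1}e^{2n}\,n^{n/(1000t^4)}$ templates. Each of them has at most $H^Ln^{L+3/5}$ stars.
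\end{lemma}

\begin{proof}
By Cayley's formula, there are at most $n^{n-1}2^n$ marked trees. By \eqref{eq:lattice}, the number of sets $\hat A$ is at most $(1+(21C_0dt)^d)^{n^{1/10}}\le e^n$. Now choose the points in (T3) one cell at a time, starting from the root. By \eqref{eq:lattice}, each cell has at most $n^{1/10}(21t^2)^{2d}$ options. This is at most $n^{t^2}$, since $2d\le\frac15t\log n$ and $\log(21t^2)\le3t$. There are at most $n/(1000t^6)$ cells, which gives the first claim.

To specify a star, first choose $w_1,\dots,w_L$ in $n^L$ ways. By (T4), at most $n^{3/5}$ cells $W$ then satisfy \eqref{eq:star}. Each of them offers at most $H^L$ choices of $v_1,\dots,v_L$.
\end{proof}

\begin{proposition}[Existence of a witness]\label{prop:witness}
Let $G$ be a connected $\Delta$--regular graph on $[n]$ in which every ball of radius $h$ has at least $1000t^6$ vertices. Suppose that some $1$--Lipschitz map $x$ from $G$ to a $d$--dimensional normed space $X$ is $35h$--sparse. Then $G$ contains all edges of some witness.
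\end{proposition}

\begin{proof}
\emph{Step 1: the tree.}
Take a maximal set of vertices with mutual distances greater than $2h$, and call its elements seeds. The balls of radius $h$ around the seeds are disjoint, so the number $m$ of seeds is at most $n/(1000t^6)$. Every vertex is within distance $2h$ of a seed.

Join each vertex that is not a seed to a neighbor that is closer to the set of seeds. This gives a spanning forest of $m$ trees, each rooted at a seed and of depth at most $2h$. Their vertex sets are the cells. Extend the forest to a spanning tree $T$ of $G$ by adding $m-1$ marked edges. Then (T1) holds.

Let $s(v)$ be the seed in the cell of $v$, and put $z_v=(x_{s(v)}-x_{s(1)})/(5h)$. The map $z$ has a constant value $z_W$ on each cell $W$. Adjacent vertices have seeds at distance at most $4h+1\le5h$. Together with the sparsity of $x$, this gives two facts:
\begin{align}
&z_w-z_v\in B_X\ \text{ for every edge }\{v,w\}\text{ of }G;\label{eq:zlip}\\
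&\text{every ball of radius $7$ in $X$ contains $z_W$ for fewer than $\sqrt n$ cells $W$.}\label{eq:zsparse}
\end{align}

\emph{Step 2: the template.}
By Lemma~\ref{lem:pisier}, there is $A\subset B_X$ with $|A|\le n^{1/10}$ and $B_X\subset A+2tB_2$. Let $\hat A=\{\hat a:a\in A\}$. Then (T2) holds by \eqref{eq:radius}.

Orient the edges of $G$ outside $T$ arbitrarily. There are at least $n/2$ of them, since $\Delta\ge3$. For each such edge $e=(v,w)$, use \eqref{eq:zlip} to write
\[
z_w-z_v=a_e+b_e,\qquad a_e\in A,\qquad |b_e|\le2t .
\]
Note that also $\|b_e\|_X\le2$. Let $E_W$ be the set of these edges with tail $v\in W$. Let $\bar b_W$ be the average of $b_e$ over $E_W$, with $\bar b_W=0$ if $E_W$ is empty. Put $y_W=z_W+\bar b_W$, and round $z_W,y_W$ to $\hat z_W,\hat y_W$. Property (T3) follows from $|\bar b_W|\le2t$ and from \eqref{eq:zlip} applied to the marked edges.

To check (T4), suppose that $p\in\hat y_W+\cK$. Then $p\in y_W+\conv A+\frac4tB_2$. Since $\|\bar b_W\|_X\le2$ and $\conv A\subset B_X$, we obtain
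\[
z_W\in p+3B_X+\tfrac4tB_2 .
\]
By Lemma~\ref{lem:pisier}, the set on the right is covered by $n^{1/10}$ balls of radius $7$ in $X$. By \eqref{eq:zsparse}, it contains $z_W$ for at most $n^{3/5}$ cells.

\emph{Step 3: the stars.}
Split each $E_W$ uniformly at random into $\lfloor|E_W|/L\rfloor$ groups of size $L$ and a remainder. The total number of groups is at least $n/(2L)-m\ge n/(4L)$. Each group $\Gamma\subset E_W$ is a uniform sample without replacement, so
\[
\EE\,\Big|\frac1L\sum_{e\in\Gamma}b_e-\bar b_W\Big|^2\le\frac{4t^2}L\le\frac1{4t^2}.
\]
Call $\Gamma$ \emph{good} if this deviation is at most $1/t$. Each group is good with probability at least $3/4$, so some splitting has at least $g$ good groups. For a good group $\Gamma=\{(v_i,w_i):i\le L\}\subset E_W$,
\[
\frac1L\sum_{i=1}^Lz_{w_i}=y_W+\frac1L\sum_{e\in\Gamma}a_e+\Big(\frac1L\sum_{e\in\Gamma}b_e-\bar b_W\Big)\in y_W+\conv A+\tfrac1tB_2 .
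\]
Rounding $z$, $y$ and $A$ adds a Euclidean error of at most $3/(2t)$, so \eqref{eq:star} holds. The good groups are disjoint and avoid $T$. Any $g$ of them therefore complete the template to a witness.
\end{proof}

\section{Covering the image of an expander}\label{sec:entropy}

We now prove Theorem~\ref{thm:entropy}; this section is independent of Section~\ref{sec:templates}. After multiplying $x$ by $\gamma$, we may assume that
\begin{equation}\label{eq:scaled}
\|x_u-x_v\|_X\le\gamma\qquad\text{for every edge }\{u,v\},
\end{equation}
and we must cover $x(V^*)$ by balls of radius $r$. The main step approximates $x$, at a given scale, by a map whose image is mostly of small doubling dimension.

\begin{proposition}[Approximation at one scale]\label{prop:scale}
Assume \eqref{eq:scaled}, and let $1\le q\le\sqrt d$. There are maps $\psi:[n]\to\RR^d$ and $\sigma:[n]\to[0,\infty)$ with the following properties.
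\begin{enumerate}
\item $\EE_v|x_v-\psi_v|^2\le2q^5$ and $\EE_v\,\sigma_v^2\le Cd/q$.
\item Let $s,\delta>0$ and $\emptyset\ne S\subset[n]$. If $\sigma_v\le s$ on $S$, and $\delta\le|\psi_u-\psi_v|\le34\delta$ for all distinct $u,v\in S$, then $\log|S|\le Cs^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a measure on the dual ball.}
Let $D=2q^2\sqrt d\,B_{X^*}$. The ball $2\sqrt d\,B_2$ has Gaussian measure at least $3/4$. By Lemma~\ref{lem:pisier}, it is covered by $e^{C_0d/q^2}$ translates of $D$. Since $q^2\le d$, Anderson's inequality gives $\mu(D)\ge e^{-\kappa}$ with $\kappa=(C_0+1)d/q^2$.

Let $\nu=\mu(\,\cdot\,|D)$ and $U\sim\nu$. By Jensen's inequality,
\[
e^{-\EE|U|^2/(2q)}\le\EE\,e^{-|U|^2/(2q)}\le e^{\kappa}(1+1/q)^{-d/2}.
\]
Taking logarithms and using $\log(1+y)\ge y-y^2/2$, we get
\begin{equation}\label{eq:moment}
d-\EE|U|^2\le Cd/q .
\end{equation}

\emph{Step 2: the projection.}
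Let $\bv$ be a uniform vertex. Each coupling of $\bv$ with $U\sim\nu$ defines a map $v\mapsto\EE[U\mid\bv=v]$. These maps form a compact convex subset $\mathcal C$ of $(\RR^d)^n$. Indeed, $\mathcal C$ is a continuous linear image of the weak$^*$ compact convex set of conditional densities of $U$ given $\bv$, taken with respect to $\nu$.

Put $\tau=q^3/\sqrt d$. Let $b\in\mathcal C$ minimize $\EE_v|x_v-\tau b_v|^2$, fix a coupling $(\bv,U)$ that realizes $b$, and define
\[
\psi=x-\tau b .
\]
Minimality means that $\EE_v\langle\psi_v,b'_v\rangle\le\EE_v\langle\psi_v,b_v\rangle$ for all $b'\in\mathcal C$. So the pair $(\psi_\bv,U)$ maximizes $\EE\langle\psi_\bv,U\rangle$ among all couplings of its marginals. By the optimality criterion for quadratic transport \cite[Theorem 2.12]{Vil03}, there is a convex function $\phi$ with $U\in\partial\phi(\psi_\bv)$ almost surely. For each value $p$ of $\psi$, consider the closed convex set
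\[
R_p=\big\{y\in D:\ \langle y,p'-p\rangle\le\phi(p')-\phi(p)\ \text{ for all values $p'$ of }\psi\big\}.
\]
Then $U\in R_{\psi_\bv}$ almost surely, and distinct sets $R_p$ intersect inside a hyperplane. Consequently, given $\psi_\bv=p$, the vector $U$ has law $\mu(\,\cdot\,|R_p)$. By convexity, $R_p$ contains its barycenter $m_p=\EE[U\mid\psi_\bv=p]$, and $b_v\in R_{\psi_v}$ for every $v$.

\emph{Step 3: the spectral gap.}
The inclusions $b_u\in R_{\psi_u}$ and $b_v\in R_{\psi_v}$ give $\langle b_u-b_v,\psi_u-\psi_v\rangle\ge0$. Also $b_u,b_v\in D$. So for every edge $\{u,v\}$, by \eqref{eq:scaled},
\[
\tau|b_u-b_v|^2\le\langle b_u-b_v,x_u-x_v\rangle\le4q^2\sqrt d\,\gamma .
\]
Since $\EE_vb_v=\EE U=0$, the Poincar\'e inequality \eqref{eq:poincare} yields
\begin{equation}\label{eq:bsmall}
\EE_v|b_v|^2\le2d/q .
\end{equation}
Hence $\EE_v|x_v-\psi_v|^2=\tau^2\,\EE_v|b_v|^2\le2q^5$.

\emph{Step 4: the sets $R_p$ are large.}
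Let $T_p$ be Caffarelli's map for $R_p$. For $v$ with $\psi_v=p$, define
\[
\sigma_v^2=\EE|T_p(Z)-Z|^2 .
\]
Note that $|m_p|=|\EE(T_p(Z)-Z)|\le\sigma_v$. Applying \eqref{eq:cocoercive} to two independent copies of $Z$ gives $\EE\langle T_p(Z),Z\rangle\ge\EE|T_p(Z)|^2-|m_p|^2$. Therefore
\[
\sigma_v^2\le d-\EE|T_p(Z)|^2+2|m_p|^2 .
\]
Now average over $v$. The terms $\EE|T_p(Z)|^2$ average to $\EE|U|^2$. Since $m_p=\EE[b_\bv\mid\psi_\bv=p]$, the terms $|m_p|^2$ average to at most $\EE_v|b_v|^2$. By \eqref{eq:moment} and \eqref{eq:bsmall}, we obtain $\EE_v\,\sigma_v^2\le Cd/q$. This completes the proof of (1).

\emph{Step 5: packing.}
Let $S$ be as in (2), and fix $p\in\psi(S)$. Almost surely $T_p(Z)\in R_p$. For each $p'\in\psi(S)$ we have $m_{p'}\in R_{p'}$, and so
\[
\langle T_p(Z),p'-p\rangle\le\phi(p')-\phi(p)\le\langle m_{p'},p'-p\rangle\le34\delta s .
\]
It follows that
\[
\EE\max_{p'\in\psi(S)}\langle Z,p'-p\rangle\le34\delta s+34\delta\,\EE|Z-T_p(Z)|\le68\delta s .
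\]
By Sudakov's inequality, the left side is at least $c\,\delta\sqrt{\log|S|}$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $M$ be a large universal constant, and put $r_j=M8^j$. Let $J\ge0$ be the least integer with $8^J\ge d$. For $0\le j<J$, apply Proposition~\ref{prop:scale} with $q=2^j$ to obtain maps $\psi^j,\sigma^j$, and set
\[
V_j=\big\{v:\ |x_v-\psi^j_v|\le r_j/4\ \text{ and }\ (\sigma^j_v)^2\le Md\,2^{-j/2}\big\}.
\]
By Markov's inequality, $V_j$ omits at most a fraction $32M^{-2}2^{-j}+CM^{-1}2^{-j/2}$ of the vertices.

Next, \eqref{eq:poincare}, \eqref{eq:radius}, \eqref{eq:scaled} and $\gamma\le2$ give $\EE_v|x_v-\EE x|^2\le4C_0^2d^2$. So the set $V_J=\{v:|x_v-\EE x|\le r_J\}$ omits at most a fraction $4C_0^2/M^2$. For $M$ large, $V^*=\bigcap_{j\le J}V_j$ has at least $n/2$ elements.

Fix $j<J$, and consider the part of $x(V^*)$ inside a Euclidean ball of radius $r_{j+1}=8r_j$. Choose in it a maximal subset with mutual distances greater than $r_j$. The corresponding values of $\psi^j$ have mutual distances between $r_j/2$ and $17r_j$. By Proposition~\ref{prop:scale}(2), this subset has at most $\exp(CMd\,2^{-j/2})$ points. Thus that part of $x(V^*)$ is covered by so many Euclidean balls of radius $r_j$.

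The whole of $x(V^*)$ lies in one Euclidean ball of radius $r_J$. Descending from that scale and summing a geometric series gives
\[
\log N\big(x(V^*),r_jB_2\big)\le Cd\,2^{-j/2}\qquad\text{for all }j\ge0 .
\]
Lemma~\ref{lem:pisier} with $t=2^j$ now yields $\log N(x(V^*),M16^jB_X)\le Cd\,2^{-j/2}$. Since $2^{-j/2}=(16^j)^{-1/8}$, this proves the theorem for $r\ge M$. For $1\le r<M$, combine the case $j=0$ with $N(MB_X,B_X)\le(1+2M)^d$.
\end{proof}

\section{Bi-Lipschitz non-embedding}

\subsection{Non-embedding in the presence of a cluster}
We first convert a cluster into a lower bound on the dimension.

\begin{lemma}\label{lem:cluster}
Let $G$ be a connected $\Delta$--regular graph on $[n]$, with $n\ge\Delta^{20}$. Let $x:G\to X$ satisfy \eqref{eq:embedding}, and put $d=\dim X$ and $r_0=\frac{\log n}{10\alpha\log\Delta}$. If $x$ is not $K$--sparse, then
\[
K>r_0\qquad\text{and}\qquad d\,\log(1+2K/r_0)\ge\tfrac14\log n .
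\]
In particular,
\begin{equation}\label{eq:volumetric}
d\ge c(\Delta,K)\,\frac{\log n}{\log\big(2+\frac{\alpha}{\log n}\big)} .
\end{equation}
\end{lemma}

\begin{proof}
Vertices mapped into one ball of radius $r_0$ have mutual graph distances at most $2\alpha r_0=\frac15\log_\Delta n$. There are therefore at most $\Delta n^{1/5}\le n^{1/4}$ of them. Some ball of radius $K$ contains the images of $\sqrt n$ vertices, so $K>r_0$. That ball is covered by $(1+2K/r_0)^d$ balls of radius $r_0$, so $(1+2K/r_0)^d\ge n^{1/4}$.
\end{proof}

\subsection{Random graphs have no sparse Lipschitz maps}

\begin{proposition}\label{prop:union}
Let $\Delta\ge3$, let $n$ be sufficiently large, and assume \eqref{eq:parameters}. The probability that $\bG\sim\dreg$ satisfies the hypotheses of Proposition~\ref{prop:witness}, for some $d$--dimensional $X$ and some $x$, is at most
\[
\exp\Big(C_\Delta hn-\frac{n\log n}{1000\,t^4}\Big).
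\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:witness}, it suffices to bound the expected number of witnesses contained in $\bG$. The stars of a witness form an unordered set, and $\binom Ng\le(eN/g)^g$. By Lemmas~\ref{lem:count} and \ref{lem:spread}, the expectation is at most
\[
n^{n-1}e^{2n}\,n^{n/(1000t^4)}\cdot\Big(\frac{eH^Ln^{L+3/5}}g\Big)^g\cdot\Big(\frac{C_\Delta}n\Big)^{n-1+gL}.
\]
The factors $n^{n-1+gL}$ cancel. Since $gL\le n$ and $H=\Delta^{2h+1}$, what remains is at most
\[
e^{C_\Delta hn}\;n^{n/(1000t^4)}\,\big(en^{3/5}/g\big)^g .
\]
Finally, $g\ge n/(136t^4)\ge en^{9/10}$. Hence $(en^{3/5}/g)^g\le n^{-3g/10}\le n^{-n/(500t^4)}$.
\end{proof}

\begin{theorem}[Clusters in random regular graphs]\label{thm:clusters}
For each $\Delta\ge3$ there is $C_1=C_1(\Delta)$ such that $\bG\sim\dreg$ has the following property with probability $1-o(1)$. For every $d\ge1$, no $1$--Lipschitz map from $\bG$ to a $d$--dimensional normed space is $K$--sparse with
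\[
K=C_1\log\Big(2+\frac d{\log n}\Big).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:friedman}, we may restrict to the event that $\bG$ has spectral gap at least $\gamma=\gamma_\Delta$; in particular $\bG$ is connected. For each $d$, put $t=\max\{2,\,10C_0d/\log n\}$. Then $\log t\le C\log(2+d/\log n)$, so it suffices to find a cluster of radius $C_\Delta\log t$.

If $t>(\log n)^{1/5}$, then $d\le t\log n\le t^6$, and Lemma~\ref{lem:naor} supplies the cluster.

Otherwise \eqref{eq:parameters} holds with
\[
h=\bigg\lceil\frac{\log(1000t^6)}{\log(1+\gamma/2)}\bigg\rceil\le C_\Delta\log t .
\]
By \eqref{eq:growth}, all balls of radius $h$ in $\bG$ have at least $1000t^6$ vertices. We have $h\le C_\Delta\log\log n$, while $t^{-4}\log n\ge(\log n)^{1/5}$. So the bound in Proposition~\ref{prop:union} is at most $e^{-n}$ for large $n$. A union bound over the at most $\log^2n$ relevant values of $d$ shows that, with probability $1-o(1)$, there is no $35h$--sparse $1$--Lipschitz map for any of them.
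\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Assume that $\bG$ is connected and has the property in Theorem~\ref{thm:clusters}. Let $x$ be an embedding with distortion $\alpha$ in dimension $d$. We apply Lemma~\ref{lem:cluster} with $K=C_1\log(2+d/\log n)$.

If $r_0\ge C_1\log4$, then $K>r_0$ gives $2+d/\log n>e^{r_0/C_1}\ge4$. Hence
\[
d\ge\tfrac12\,e^{r_0/C_1}\log n=\tfrac12\,n^{c/\alpha}\log n,\qquad c=\frac1{10\,C_1\log\Delta},
\]
which implies the claim.

If $r_0<C_1\log4$, then $n^{c/\alpha}<4$, and it suffices to prove \eqref{eq:volumetric} with a constant depending only on $\Delta$. This is immediate when $d\ge\log n$. When $d<\log n$, the map $x$ is not $(C_1\log3)$--sparse, and Lemma~\ref{lem:cluster} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is part of \eqref{eq:known}. For large $n$, the lower bound is Theorem~\ref{thm:random} with $\Delta=4$. The finitely many remaining values of $n$ are handled by decreasing $c$.
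\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expanders}]
By decreasing $c$, we may assume $n\ge\Delta^{20}$. Let $x$ be an embedding with distortion $\alpha$ in dimension $d$. Apply Theorem~\ref{thm:entropy} with $r=(1+4Cd/\log n)^8$, where $C$ is the constant in that theorem. Half of the vertices are then mapped into $n^{1/4}$ balls of radius $K=r/\gamma$. So $x$ is not $K$--sparse, and Lemma~\ref{lem:cluster} applies.

If $\gamma r_0\ge2^8$, then $K>r_0$ gives $4Cd/\log n\ge\frac12(\gamma r_0)^{1/8}$, which implies the claim. Otherwise $\log n/\alpha$ is bounded in terms of $\Delta$ and $\gamma$. In that case either $d\ge\log n$, or $x$ is not $\gamma^{-1}(1+4C)^8$--sparse and \eqref{eq:volumetric} finishes the proof.
\end{proof}

\begin{remark}\label{rem:tail}
For $t=2$ and $h=64000$, the growth hypothesis of Proposition~\ref{prop:witness} holds in every large connected graph. Proposition~\ref{prop:union} and \eqref{eq:volumetric} then show that the probability that $\bG$ is connected and $\dim_\alpha(\bG)<c\log n/\log(2+\alpha/\log n)$ for some $\alpha\ge1$ is at most $e^{-cn\log n}$, where $c=c(\Delta)$. This recovers the tail estimate of \cite{AT25}.
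\end{remark}

\medskip
\noindent{\bf An open problem.}
For sublogarithmic distortion, Theorem~\ref{thm:expanders} gains only a power of $\log n/\alpha$ over $\log n$, while Theorem~\ref{thm:random} gains an exponential. We have not been able to close this gap for arbitrary expanders. A positive answer to the following question would extend Theorem~\ref{thm:random} to all of them.

\begin{problem}
Does Theorem~\ref{thm:entropy} hold with $\exp(Cd\,e^{-cr})$ in place of $\exp(Cd\,r^{-1/8})$?
\end{problem}

\begin{thebibliography}{ADTT25}

\bibitem[ABN11]{ABN11}
I.~Abraham, Y.~Bartal and O.~Neiman, \emph{Advances in metric embedding theory}, Adv. Math. 228 (2011), 3026--3126.

\bibitem[ADTT25]{ADTT25}
D.~J. Altschuler, P.~Dodos, K.~Tikhomirov and K.~Tyros, \emph{Metric Poincar\'e inequalities for graphs}, arXiv:2509.25489.

\bibitem[AT25]{AT25}
D.~J. Altschuler and K.~Tikhomirov, \emph{Metric dimension reduction modulus for superlogarithmic distortion}, arXiv:2507.02785.

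\bibitem[Bou85]{Bou85}
J.~Bourgain, \emph{On Lipschitz embedding of finite metric spaces in Hilbert space}, Israel J. Math. 52 (1985), 46--52.

\bibitem[Caf00]{Caf00}
L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem[Fri08]{Fri08}
J.~Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008), no.~910.

\bibitem[GJ20]{GJ20}
N.~Gozlan and N.~Juillet, \emph{On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. 120 (2020), 434--463; arXiv:1808.02681.

\bibitem[JL84]{JL84}
W.~B. Johnson and J.~Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. 26 (1984), 189--206.

\bibitem[JLS87]{JLS87}
W.~B. Johnson, J.~Lindenstrauss and G.~Schechtman, \emph{On Lipschitz embedding of finite metric spaces in low dimensional normed spaces}, Lecture Notes in Math. 1267, Springer, 1987, 177--184.

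\bibitem[Mat96]{Mat96}
J.~Matou\v{s}ek, \emph{On the distortion required for embedding finite metric spaces into normed spaces}, Israel J. Math. 93 (1996), 333--344.

\bibitem[Nao17]{Nao17}
A.~Naor, \emph{A spectral gap precludes low-dimensional embeddings}, Proc. 33rd International Symposium on Computational Geometry, 2017; arXiv:1611.08861.

\bibitem[Nao18]{Nao18}
A.~Naor, \emph{Metric dimension reduction: a snapshot of the Ribe program}, Proc. ICM 2018, Vol.~1, 759--838.

\bibitem[Nao21]{Nao21}
A.~Naor, \emph{An average John theorem}, Geom. Topol. 25 (2021), 1631--1717.

\bibitem[PP26]{PP26}
G.~Paouris and R.~Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem[Pis81]{Pis81}
G.~Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp.~V, \'Ecole Polytechnique.

\bibitem[Pis89]{Pis89}
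G.~Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge Tracts in Math. 94, Cambridge University Press, 1989.

\bibitem[Vil03]{Vil03}
C.~Villani, \emph{Topics in optimal transportation}, Graduate Studies in Math. 58, Amer. Math. Soc., 2003.

\bibitem[Wor99]{Wor99}
N.~C. Wormald, \emph{Models of random regular graphs}, in Surveys in Combinatorics 1999, Cambridge University Press, 239--298.

\end{thebibliography}

\end{document}
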